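\documentclass[a4paper]{amsart}
\usepackage{amssymb,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem{question}[equation]{Question}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\FF}{\mathbb F_2}
\newcommand{\CC}{\mathcal C}
\newcommand{\Y}{\mathcal Y}
\newcommand{\ktop}{K^{\mathrm{top}}}
\newcommand{\ess}{\mathrm{ess}}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\girth}{girth}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\pr}{pr}

\begin{document}
\title{Coarse embeddability does not imply the Baum--Connes conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

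\begin{abstract}
We construct a finitely generated group $\Gamma$ which embeds coarsely into Hilbert space, and a projection in $C_r^*(\Gamma)$ whose class has infinite order in the cokernel of the assembly map. Thus the Baum--Connes conjecture with trivial coefficients fails for a group which contains no expander and has a $\gamma$-element. The class is detected by a Fredholm index on exotic crossed products by hyperbolic groups.
\end{abstract}
\maketitle

\section{Introduction}

Let $\Gamma$ be a countable group acting on a $C^*$-algebra $A$. Between the universal and the reduced crossed product there are in general many exotic completions. They share much of the classical theory; see \cite{KLQ} and, for fixed-point algebras and imprimitivity theorems, \cite{BE}. One of the main reasons to study them is the Baum--Connes conjecture \cite{BCH}, which predicts that the assembly map
\[
\mu\colon \ktop_*(\Gamma;A)\to K_*(A\rtimes_r\Gamma)
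\]
is an isomorphism. Higson, Lafforgue and Skandalis \cite{HLS} disproved this for suitable $A$, and Baum, Guentner and Willett \cite{BGW} proposed an exotic crossed product as a remedy. The original conjecture, with $A=\C$, was disproved only recently by OpenAI, who showed that both surjectivity \cite{OA1} and injectivity \cite{OA2} can fail.

The constructions in \cite{HLS,OA1} need an expander in the Cayley graph. The standard hypothesis which excludes expanders is coarse embeddability into Hilbert space, and it gives a large part of the conjecture. A coarsely embeddable group satisfies the coarse Baum--Connes conjecture \cite{Yu}, its assembly map is split injective \cite{STY}, and it has a $\gamma$-element \cite{Tu}. If the embedding is an orbit of an affine isometric action, the whole conjecture holds \cite{HK}. We show that this equivariance cannot be dropped, even for trivial coefficients.

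\begin{theorem}\label{main}
There are a finitely generated group $\Gamma$ and a projection $p\in C_r^*(\Gamma)$ such that
\begin{enumerate}
\item $\Gamma$ embeds coarsely into Hilbert space;
\item no nonzero multiple of $[p]$ lies in the range of $\mu\colon\ktop_0(\Gamma)\to K_0(C_r^*(\Gamma))$.
\end{enumerate}
In particular, $\Gamma$ has a $\gamma$-element which does not act as the identity on $K_0(C_r^*(\Gamma))$, even rationally.
\end{theorem}

Our group has the form $V\rtimes(G\rtimes\Z/2)$, where $G$ is a graphical small cancellation group and $V$ is an $\FF$-vector space. The relators of $G$ are homology covers, so they carry many almost invariant vectors. The group ring of $\Gamma$ contains two Laplacians $\Delta_a,\Delta_b$, which are exchanged by the generator $s$ of $\Z/2$. We arrange that on each relator one of them dominates the other near the bottom of the spectrum. This makes an explicit self-adjoint combination $H$ of $\Delta_a,\Delta_b$ and $s$ invertible, and $p$ is its positive spectral projection. In the limit the two kinds of relators become indistinguishable, and a single vector appears on which $H$ has the opposite sign to $s$. This gives an index which vanishes on the range of $\mu$.

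We borrow several ideas. Marking relators by points of the dual of a module, and ordering them by their distance from a root, is the method of \cite{OA1}, which builds on \cite{Au}. The codes used there have large distance and create expanders of their own. Ours allow sparse errors, but force the errors to respect the domination. Homology covers were used for coarse embeddings in \cite{AGS} and as relators in \cite{AO,Os}. Lifting to hyperbolic approximations of $G$ also appears in \cite{AF}.

After the preliminaries in \S2 we define $\Gamma$ in \S3 and study its geometry in \S4. We prove that $H$ is invertible in \S5. Part (2) of the theorem is proved in \S6 and part (1) in \S7.

\section{Preliminaries}

\subsection{The assembly map}
The assembly map factors through the universal crossed product, and hence through every exotic one. We use three further facts.
\begin{enumerate}[(A1)]
\item For a hyperbolic group the assembly map is an isomorphism for all coefficients \cite{La}.
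\item If $V$ is abelian, the assembly map of $V\rtimes G$ factors through the assembly map of $G$ with coefficients in $C^*(V)$ \cite{CE}.
\item If $G=\varinjlim G_m$ and $A=\varinjlim A_m$ compatibly, where the structure maps need not be injective, then $\ktop_*(G;A)=\varinjlim\ktop_*(G_m;A_m)$. This is compatible with assembly into the universal crossed products. See \cite{BEL} for the group variable and \cite{CE} for the coefficients.
\end{enumerate}

\subsection{Localisation}\label{loc}
Let a group act on a measure space $\Y$, preserving the measure. A finite sum $x=\sum f_gu_g$ acts on $L^2(\Y)$. Put $\|x\|_1=\sum\|f_g\|_\infty$. We use two standard estimates.

(a) Let $\phi=(\phi_j)$ satisfy $\sum\phi_j^2=1$, and suppose $\|\phi(y)-\phi(g^{-1}y)\|_2\le\eta$ for the $g$ occurring in $x$. Then the isometry $\xi\mapsto(\phi_j\xi)_j$ intertwines $x$ with $\bigoplus x$ up to $\eta\|x\|_1$. So, up to this error, $x$ can be estimated on the supports of the $\phi_j$ separately.

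(b) Let the group act on a set $I$ with finite stabilisers, and let $\zeta\colon\Y\to\Prob(I)$ be measurable. Suppose $\|\zeta(y)-g\zeta(g^{-1}y)\|_1\le\eta^2$ whenever $f_g(y)\xi(g^{-1}y)\ne0$. Then
$\|x\xi\|\le(\|x\|_r+\eta\|x\|_1)\|\xi\|$,
where $\|x\|_r$ is the reduced norm. To see this, apply the isometry $\xi\mapsto\xi\sqrt\zeta\in L^2(\Y)\otimes\ell^2(I)$. Its target is contained in a regular representation.

\begin{lemma}\label{hyp}
Let $G$ be a hyperbolic group, and let $G^+$ be a finite extension acting on its Cayley graph. Given $\rho,\eta>0$, there are $n$ and $\zeta\colon G\to\Prob(B(1,n))$ with $\|g\zeta(y)-\zeta(y')\|_1\le\eta$ whenever $g\in G^+$, $d(1,g\cdot1)\le\rho$, $|y|\ge n$ and $d(gy,y')\le\rho$.
\end{lemma}
\begin{proof}
The action on the boundary is amenable \cite{Ad}. So there is a continuous map from the boundary to the probability measures on a finite set which is $\eta/2$-equivariant for these $g$. Extend it continuously to the Gromov compactification. If $y$ tends to a boundary point $z$, then $y'$ tends to $gz$. The claim follows by compactness.
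\end{proof}

\subsection{Graphical small cancellation}
Let $G$ be presented by a family of labelled graphs with the condition $Gr'(1/6)$. This means that the labelling is reduced and that every piece in a simple cycle has less than one sixth of its length. A \emph{piece} is a labelled path with two occurrences which are not related by a label-preserving automorphism. We need the following facts; see \cite{Gr} and \cite[\S2]{GS}.
\begin{enumerate}[(S1)]
\item Each graph embeds isometrically, with convex image, in the Cayley graph.
\item A nonempty reduced word which is trivial in $G$ contains more than half of a simple cycle of one of the graphs. If there are finitely many graphs, all finite, then $G$ is hyperbolic.
\item A simple closed curve in the Cayley graph bounds a disc diagram whose faces are labelled by simple cycles and whose interior arcs are pieces. Suppose there are at least two faces. Put $k(\Pi)=6-2e-i$ for a face $\Pi$ with $e$ exterior and $i$ interior maximal arcs. Then $\sum k(\Pi)\ge6$.
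\item Suppose the boundary of such a diagram has two sides, and $i\ge4$ for every face whose only exterior arc lies in one side. Then every face consists of one segment of each side and at most two interior arcs.
\end{enumerate}

\subsection{Homology covers}
Let $Z$ be a finite connected graph with base point $z_0$. Its mod $k$ homology cover is
\[
Z^{(k)}=\{(z,y): y\in C_1(Z;\Z/k),\ \partial y=z-z_0\},
\]
where moving along an edge adds that edge to $y$. The deck group is $H_1(Z;\Z/k)$. For a finite abelian group $\Lambda$, the \emph{lamplighter graph} over $Z^{(k)}$ has as vertices the pairs $(v,x)$ with $v\colon Z^{(k)}\to\Lambda$ and $x\in Z^{(k)}$. An edge either moves $x$ or changes $v(x)$. The next lemma combines the walls of \cite{AGS} and \cite{CSV}.

\begin{lemma}\label{lamp}
Fix $k$ and $\Lambda$, and let $Z$ run through a sequence of graphs of bounded degree whose girths tend to infinity. Then the lamplighter graphs over $Z^{(k)}$ have uniformly Lipschitz and uniformly proper maps to Hilbert space.
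\end{lemma}
\begin{proof}
For an edge $e$ of $Z$, let $y_e(x)$ be the coefficient of $e$ in $x$. Let $\theta_e(v,x)$ consist of $y_e(x)$ and the restriction of $v$ to $\{y_e\ne y_e(x)\}$. The number of $e$ at which two vertices have different $\theta_e$ is the square of a Hilbertian distance, and it is at most $1$ for neighbours.

Suppose this number is at most $l<\girth Z$ for $(v,x)$ and $(v',x')$. Let $x''$ be $x'$ or a point where $v\ne v'$. Then $y(x'')-y(x)$ is supported on at most $l$ edges, which form a forest. So it is the chain of a path, and $d(x,x'')\le l$. This bounds the distance of the two vertices. Only finitely many of the graphs have girth at most $l$.
\end{proof}

\section{The group}

\subsection{The relators}
Fix a free subgroup $F'\subset SL_2(\Z)$ with basis $a_1,\dots,a_4$, $c_1,\dots,c_4$. We identify right actions of free groups with their Schreier graphs. For functions on an $F'$-graph put $\pi(g)\xi(x)=\xi(xg)$ and
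\[
\|\nabla\xi\|^2=\tfrac12\bigl(\|\xi-\pi(c_1)\xi\|^2+\|\xi-\pi(c_2)\xi\|^2\bigr).
\]
For large primes $q$, the $F'$-graph $Z=SL_2(\mathbb F_q)$ has girth at least a constant times $\log q$ \cite{Ma}. By \cite{BG} there is $\kappa$, independent of $q$, with $\|f\|\le\kappa\|\nabla f\|$ for all $f$ of mean zero on $Z$.

The proof of Proposition~\ref{dom} will give an integer $C_0\ge1$ which depends only on $\kappa$. Put
\[
K=4C_0,\qquad \varepsilon=\frac1{200C_0},\qquad r=\Bigl\lfloor\frac{\girth Z}{1000(K+1)}\Bigr\rfloor .
\]
Then $|Z|^2\le e^{C_1r}$ for a constant $C_1$. Let $L$ be a large integer, which depends only on $C_1$ and is specified in Lemma~\ref{labels}.

Let $F$ be the free group on $a_1,\dots,a_4,b_1,\dots,b_4$. Let $s$ be the automorphism exchanging $a_i$ and $b_i$, and let $F^+=F\rtimes\langle s\rangle$. Our alphabet $S$ consists of the pairs $(a_i,l)$ and $(b_i,l)$ with $0\le l\le L$, and their inverses. So each letter has a \emph{colour} $a_i^{\pm1}$ or $b_i^{\pm1}$, and a \emph{number} $l$. Let $\Lambda$ be the $\FF$-vector space with basis $\delta_0,\delta_a,\delta_b$ and $\delta_\sigma$ for $\sigma\in S$. The involution $s$ acts on $S$ and on $\Lambda$; it fixes $\delta_0$ and exchanges $\delta_a$ and $\delta_b$.

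Let $B$ be the ball of radius $K$ in $F_a=\langle a_1,\dots,a_4\rangle$. Put $D=\FF^{4K}\times D_2$, where $D_2$ is the space of families $(\alpha_w)_{w\in B}$ of linear forms on $\Lambda$ which vanish on $\delta_b$. Identify $\FF^4$ with the list consisting of the eight elements $a_i^{\pm1}$ and eight copies of $1$. Then each $d\in D$ determines a product $w_d\in B$ of $K$ entries of the list, and a family $(\alpha^d_w)_{w\in B}$.

For large $q$ we can choose a $D$-valued cochain $\beta$, supported on the $c_1$- and $c_2$-edges of $Z$, with the following property:
\begin{equation}\label{frust}
\begin{gathered}
\text{for every character $\chi\neq1$ of $D$ and every $f\colon Z\to\{\pm1\}$, at least $|Z|/10$}\\
\text{of the pairs $(z,i)$, $i=1,2$, satisfy $f(zc_i)\ne\chi(\beta(z,c_i))f(z)$.}
\end{gathered}
\end{equation}
Indeed, by Hoeffding's inequality a random $\beta$ fails with probability at most $|D|\,2^{|Z|}e^{-0.81|Z|}$.

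Put $X=Z^{(6)}$ and $\bar X=Z^{(3)}$, and write $x\mapsto\bar x$ for the covering map. The deck group of $X\to Z$ is $Q=Q_2\times Q_3$, with $Q_k$ of exponent $k$, and $\bar X=X/Q_2$. Define $d\colon X\to D$ by $d(z,y)=\beta(y\bmod2)$. By \eqref{frust}, $\beta$ maps $Q$ onto $D$. So $(z,y)\mapsto(z,d(z,y))$ is a normal covering of $X$ onto $Y=Z\times D$. For large $q$ we have $|Y|\le e^{C_1r}$.

The function $d$ is invariant under all $a_i$ and under $c_4$. We may therefore turn $X$ and $Y$ into $F$-graphs by keeping the $a_i$ and putting
\[
xb_i=xc_i\quad(i\le3),\qquad xb_4=xc_4w_{d(x)}.
\]
This slides the end points of the $c_4$-edges along $a$-paths, which is a homotopy equivalence. The $F$- and $F'$-metrics agree up to a factor $K+1$. The $F$-graphs $X$ and $Y$ are connected and have girth at least $1000r$, and $X\to Y$ is still a normal covering. Unless stated otherwise, we regard $X$ and $Y$ as $F$-graphs.

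The reason for this construction is that functions of low energy do not see $d$. Put $\varepsilon_1=1/(100(1+4\kappa))$, and let $\mathcal S\subset\ell^2(X)$ be the spectral subspace of $\nabla^*\nabla$ for $[0,\varepsilon_1^2]$.

\begin{lemma}\label{indep}
Let $T$ be an operator on $\ell^2(X)$ which commutes with $Q_2$. Then
$\langle 1_{\{d=d_0\}}T\xi,\xi\rangle=|D|^{-1}\langle T\xi,\xi\rangle$ for all $d_0\in D$ and $\xi\in\mathcal S$.
\end{lemma}
\begin{proof}
The space $\mathcal S$ is $Q$-invariant. So it suffices to show that $\langle(\chi\circ d)T\xi,\xi'\rangle=0$ for $\chi\ne1$ and for $Q$-eigenvectors $\xi,\xi'\in\mathcal S$. We use normalised counting measures and assume $\|\xi\|=\|\xi'\|=1$.

The function $|\xi|$ descends to $Z$ and has $\|\nabla|\xi|\|\le\varepsilon_1$. Hence $\||\xi|-1\|\le2\kappa\varepsilon_1$. Write $\xi=|\xi|u$, where $u$ is a unimodular $Q$-eigenfunction with the same character. Then $\|\nabla u\|\le(1+4\kappa)\varepsilon_1=1/100$. Define $u'$ in the same way and put $v=(\bar uu')^3$, so that $\|\nabla v\|<1/10$.

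If the inner product is nonzero, then $\bar uu'$ transforms under $Q_2$ like $\chi\circ d$. Hence $v\cdot(\chi\circ d)$ is $Q$-invariant. For $\lambda\in\mathbb T$ consider the function $f=\operatorname{sign}\operatorname{Re}(\lambda v\cdot(\chi\circ d))$ on $Z$. For random $\lambda$, the pair $(z,i)$ is counted in \eqref{frust} with probability at most $|v(x)-v(xc_i)|/2$, where $x$ lies over $z$. The expected number of such pairs is less than $|Z|/10$, a contradiction.
\end{proof}

\subsection{The labels}
We choose a sequence of such graphs $X_n\to Y_n$, with numbers $r_n$. We label $Y_n$ and pull the labelling back to $X_n$. Small cancellation labellings exist by \cite{Os}, but we also need to know their local statistics, so we construct them directly.

To label an $F$-graph is to give each edge a number in $\{0,\dots,L\}$. A labelling is \emph{raw} if it does not use $0$. We write $sY$ for $Y$ with the colours $a_i$ and $b_i$ exchanged.

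Suppose $Y_j$ has been labelled. A reduced path of length $r_j$ in a raw labelled graph is \emph{$j$-bad} if some path in $Y_j\sqcup sY_j$ has the same colours, and the same numbers in at least half of the positions. For $n\le\infty$, let $\ell_n$ be the operation which puts the number $0$ on every edge of every $j$-bad path with $j\le n$. Let $\Theta$ be the space of raw labellings of the Cayley tree of $F$, with the uniform product measure.

\begin{lemma}\label{labels}
Let $L$ be large. If $Y_1,\dots,Y_{n-1}$ have been labelled and $Y_n$ is large enough, there is a raw labelling of $Y_n$ with the following properties.
\begin{enumerate}
\item After applying $\ell_{n-1}$, every reduced path of length $r_n$ carries at most $r_n/2$ zeros.
\item After applying $\ell_{n-1}$, distinct reduced paths of length $r_n$ in $Y_n\sqcup sY_n$ have distinct labels.
\item The distribution of the raw labelled balls of radius $n+r_{n-1}$ is within $1/n$ of the product distribution.
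\end{enumerate}
\end{lemma}
\begin{proof}
Choose the raw labelling at random. Then (3) holds with high probability, by the law of large numbers.

A given path of length $r_j$ is $j$-bad with probability at most
\begin{equation}\label{lambda}
2|Y_j|\,2^{r_j}L^{-r_j/2}\le\lambda^{r_j},
\end{equation}
where $\lambda\to0$ as $L\to\infty$. At most $32^{r_j}$ reduced paths of length $r_j$ pass through a given edge. So a given segment with $l$ edges lies in a bad path with probability at most $(64\lambda)^l$.

Suppose a path $\tau$ violates (1). Cover its zeros minimally by intersections of $\tau$ with bad paths, and keep every second segment. In this way we find vertex-disjoint segments of total length at least $r_n/4$, each of which is the intersection of $\tau$ with a bad path. These events are independent, because the relevant neighbourhood of $\tau$ is a tree. So (1) fails with probability at most $|Y_n|\,32^{r_n}(64\lambda)^{r_n/4}$.

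If (1) holds and two paths violate (2), their raw numbers agree in at least $r_n/2$ positions. Their $i$-th edges are different edges of $Y_n$ for every $i$, and each edge occurs at most once in each path. Hence at least $r_n/4$ of these equations are independent. The probability is at most $4|Y_n|^2\,32^{r_n}L^{-r_n/4}$. For large $L$ both bounds tend to zero with $1/r_n$.
\end{proof}

We label $Y_n$ by applying $\ell_{n-1}$ to such a raw labelling, and we also require $32\sqrt\lambda<1$. Two consequences will be needed.

First, for $j\le n\le\infty$,
\begin{equation}\label{avoid}
\text{no output of $\ell_n$ shares a labelled reduced path of length $r_j$ with $Y_j\sqcup sY_j$.}
\end{equation}
Indeed, by (1) such a path would be $j$-bad. It would then carry only zeros, which contradicts (1).

Second, let $\nu$ be the distribution of $\ell_\infty$ on $\Theta$; it is $F^+$-invariant. By (3), the distributions of the labelled balls in $X_n$, and in $sX_n$, converge to $\nu$.

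Let $G$ be the group presented by all $X_n$ and $sX_n$, and let $G_m$ be presented by those with $n\le m$. By (2) and \eqref{avoid}, pieces in $X_n$ and $sX_n$ are shorter than $r_n$. So $Gr'(1/1000)$ holds, and $G_m$ is hyperbolic. Put $G^+=G\rtimes\langle s\rangle$ and $G_m^+=G_m\rtimes\langle s\rangle$. These groups act on the Cayley graphs of $G$ and $G_m$.

A \emph{leaf} of index $n$ is a copy $X$ of $X_n$ or $sX_n$ in the Cayley graph, and we put $r_X=r_n$. Distinct leaves $X,X'$ meet in a set of diameter less than $\min(r_X,r_{X'})$. The identification of a leaf with $X_n$ or $sX_n$ is unique up to deck transformations over $Y_n$.

We take $r_1>10^4/\varepsilon$, and we choose the sequence \emph{sparse}. This means that $r_{m+1}$ exceeds finitely many numbers which are determined by the first $m$ labelled graphs; they occur in \S\S6--7. By (S2), the map $G_m\to G$ is then an isomorphism on balls of any radius prescribed in terms of these $m$ graphs.

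\subsection{The module}
For a labelled $F$-graph $W$ put $\vartheta_W(x)=\delta_0+\sum\delta_\sigma$, where $\sigma$ runs through the sixteen letters leaving $x$. For $X=X_n$ and $\psi\colon\bar X\to\Lambda$ put
\[
(\mathcal L\psi)(x)=\psi(\bar x)+\sum_{w\in B}\alpha_w^{d(x)}\bigl(\psi(\bar xw)\bigr)\,\delta_b\qquad(x\in X).
\]
Call $(t,\omega)\in\FF\times\Lambda^X$ \emph{admissible} if $\omega=t\vartheta_X+\mathcal L\psi$ for some $\psi$. This condition is invariant under deck transformations over $Y_n$. We transport it to $sX_n$ by $s$.

The map $\mathcal L$ is triangular: it changes only the $\delta_b$-coordinate, by a function of the other coordinates. Hence $\psi(\bar x)$ can be computed from $t$ and the values of $\omega$ on $B(x,K)$.

\begin{definition}
Let $\CC$ be the compact group of all \emph{configurations} $(t,\omega)\in\FF\times\Lambda^G$ which are admissible on every leaf. Let $V$ be its dual, and put
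\[
\Gamma=V\rtimes G^+ .
\]
Define $\CC_m$, $V_m$ and $\Gamma_m$ in the same way from $G_m$ and its leaves.
\end{definition}

The space $V$ is spanned by $t$ and the coordinate functionals, so $\Gamma$ is finitely generated. We have $\Gamma=\varinjlim\Gamma_m$ and $C_r^*(\Gamma)=C(\CC)\rtimes_rG^+$.

An edge $(g,g\sigma)$ of colour $a_i^{\pm1}$ is \emph{active} for $(t,\omega)$ if the following hold:
\begin{itemize}
\item $t=1$;
\item at both end points, $\omega$ has $\delta_0$-coordinate $1$ and $\delta_a$-coordinate $0$;
\item $\sigma$ is the only letter of its colour occurring in $\omega(g)$, and $\sigma^{-1}$ is the only letter of its colour occurring in $\omega(g\sigma)$.
\end{itemize}
For the colours $b_i^{\pm1}$ we use $\delta_b$ in place of $\delta_a$. At most one active edge of each colour leaves a vertex.

Let $\chi_\sigma\in C(\CC)$ be the indicator of the event that $(1,\sigma)$ is active. Put
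\[
\Delta_a=1-\tfrac18\sum\chi_\sigma u_\sigma\in\C[\Gamma],\qquad\Delta_b=s\Delta_as,
\]
where $\sigma$ runs through the letters with colours $a_i^{\pm1}$. In the regular representation on $\ell^2(G)$ given by a configuration, $8(1-\Delta_a)$ is the adjacency operator of the active $a$-edges. Finally put
\begin{equation}\label{H}
A=\frac{\Delta_a}{\Delta_a+\varepsilon},\qquad A'=sAs,\qquad H=(A'-A)+(A+A'-1)s .
\end{equation}
The element $H\in C_r^*(\Gamma)$ is self-adjoint.

\section{Roots and configurations}

Everything in this section holds for $G_m$ as well as for $G$.

\begin{lemma}\label{polygon}
Let $X$ be a leaf and $r=r_X$. Suppose that $x,x'\in X$ are joined by a concatenation of $N$ geodesics, each with fewer than $r$ edges in $X$. Then $d(x,x')\le15Nr$.
\end{lemma}
\begin{proof}
By convexity each geodesic meets $X$ in a segment. Remove these segments, cut the path at $X$, and erase loops. We obtain simple paths which meet $X$ only in their end points and consist of at most $2N$ geodesics altogether. Let $\tau$ be one of them, made of $n$ geodesics, and let $\rho\subset X$ be a geodesic with the same end points. It suffices to show that $|\rho|\le7nr$.

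Fill $\tau\rho^{-1}$ as in (S3). Each face maps into a leaf. If that leaf is not $X$, the face has fewer than $r$ edges on $\rho$. This settles the case of a single face.

Otherwise call a face \emph{special} if one of the $n+1$ corners lies in the interior of one of its exterior arcs. A special face has $k\le3$, and its leaf is not $X$. For any other face, each exterior arc is geodesic and so has at most half the length of the perimeter. Each interior arc has less than $1/1000$ of that length, and $i\ge e$. Hence $k\le0$. Suppose such a face has an edge on $\rho$.
\begin{itemize}
\item If its leaf is not $X$, then its arcs on $\rho$ are also shorter than $1/1000$ of the perimeter. This gives $k\le-1$.
\item If its leaf is $X$, it has no edge on $\tau$. Its interior arcs then contain a path from its first to its last vertex on $\rho$. So it has at most $ir$ edges on $\rho$, and these make up at most half of the perimeter. Hence $i\ge500$ and $k\le-i/2$.
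\end{itemize}
In both cases the face has at most $2r|k|$ edges on $\rho$. By (S3), the sum of $|k|$ over the faces which are not special is at most $3n-3$. Thus $|\rho|\le(n+1)r+2r(3n-3)\le7nr$.
\end{proof}

A \emph{root} is a nonempty convex subgraph $W$ which meets every leaf $X\ne W$ in a set of diameter less than $r_X$. Vertices and leaves are roots. Fix a root $W$. For a leaf $X\ne W$, let $P_X$ be the $100r_X$-neighbourhood in $X$ of the set of points of $X$ nearest to $W$. We call $X^\circ=X\setminus P_X$ the \emph{core} of $X$.

\begin{lemma}\label{cores}
Let $X\ne W$ be a leaf.
\begin{enumerate}
\item $\diam P_X\le250r_X$ and $d(X^\circ,W)\ge r_X$.
\item If $X'\ne X$ is a leaf with $d(X',W)\le d(X,W)$, then $d(X^\circ,X')\ge r_X$. In particular, distinct cores have distance at least $\min(r_X,r_{X'})$.
\item If $W$ is a vertex, the complement of all cores spans a forest.
\end{enumerate}
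\end{lemma}
\begin{proof}
A geodesic which starts in $W$ and has length at most $d(X,W)$ has no edge in $X$. Apply Lemma~\ref{polygon} with $N=3$ to paths through $W$. It shows that two nearest points have distance at most $45r_X$. It also shows that a point of $X$ at distance less than $r_X$ from $W$ is within $45r_X$ of a nearest point. This gives (1).

For (2), let $x\in X$ satisfy $d(x,X')<r_X$. Go from $x$ to $X'$, inside $X'$ to a point nearest to $W$, on to $W$, inside $W$, and back to a nearest point of $X$. The lemma with $N=5$ gives $x\in P_X$.

By (S2), a cycle avoiding the cores would contain a reduced path of length $500r_X$ in some $P_X$. Such a path is geodesic, which contradicts (1).
\end{proof}

\begin{lemma}\label{extend}
Prescribe the following data:
\begin{itemize}
\item $t\in\FF$;
\item the values of $\omega$ at all vertices outside the cores, admissibly on $W$ if $W$ is a leaf;
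\item for every leaf $X\ne W$, the values of a function $\psi_X$ on $\bar X\setminus\bar P_X$.
\end{itemize}
Then there is a unique configuration with these data, where $\psi_X$ is the function in the admissibility condition on $X$. It depends linearly on the data.

If $R+100r_m<r_{m+1}$, its value at a point $g$ with $d(g,W)\le R$ involves only leaves of index at most $m$. That value depends only on $t$, and on $W$ and the data in a ball around $g$. The radius of this ball is determined by $R$ and the first $m$ graphs.
\end{lemma}
\begin{proof}
We use induction on $d(X,W)$. By Lemma~\ref{cores}(2), a point of $P_X$ lies either in no core or in the core of a leaf strictly closer to $W$. So $\omega$ is already defined on $P_X$. The $F'$-diameter of $P_X$ is less than $\girth Z$, so $P_X$ injects into $\bar X$. Since $\mathcal L$ is triangular, there is exactly one way to define $\psi_X$ on $\bar P_X$ which gives the required values on $P_X$. This defines $\omega$ on $X^\circ$. The cores are disjoint, so no conflict arises.

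Now let $d(g,W)\le R$. If $g\in X^\circ$, then $r_X\le R$ and $d(X,W)\le R$. So $X$ has index at most $m$, and $P_X$ lies within $R+100r_m$ of $W$. By Lemma~\ref{cores}(1), the cores which meet $P_X$ again have index at most $m$. The recursion ends after at most $R+1$ steps.
\end{proof}

Suppose that the root $W$ is a labelled $F$-graph. Let $\omega_W$ be the configuration with $t=1$ given by the following data: $\omega=\vartheta_W$ on $W$, $\omega=0$ at the remaining vertices outside the cores, and $\psi_X=\delta_0$ off $\bar P_X$. The assignment $W\mapsto\omega_W$ is equivariant, and it is local in the sense of Lemma~\ref{extend}.

\begin{lemma}\label{active}
The active graph of $\omega_W$ is the disjoint union of $W$ and finite trees.
\end{lemma}
\begin{proof}
All edges of $W$ are active, so $W$ is a component. Outside $W$, the $\delta_0$-coordinate is $1$ only at points $x\in X^\circ$ with $\bar x\in\bar P_X$. Different cores are not adjacent, so every other component with an edge lies in the preimage of $\bar P_X$ in a single leaf $X$. Its edges are $F'$-paths which project into a ball of radius $251(K+1)r_X$ in $Z$. This ball is a tree, so the component is a finite tree.
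\end{proof}

\section{The spectral gap}

Fix a configuration and the corresponding regular representation on $\ell^2(G)$. For $U\subset G$, let $\Delta^U_a$ and $\Delta^U_b$ be the compressions to $\ell^2(U)$. We use the elementary inequality
\begin{equation}\label{young}
2|\xi(x)\xi(y)|\le\tfrac12|\xi(x)|^2+2|\xi(y)|^2 .
\end{equation}
Applying it to each parent $x$ and child $y$ shows that $\Delta^U_a,\Delta_b^U\ge1/4$ if the active edges in $U$ form a forest.

Put $R=1000/\varepsilon$, and let $U$ be the $(R+2)$-neighbourhood of a leaf $X$. The Cayley graph has no cycles of length $r_1$ or less, and $X$ is isometrically embedded. Hence $U$ consists of $X$ with a tree attached at each vertex.

\begin{proposition}\label{dom}
There is $C_0$, depending only on $\kappa$, such that the following holds. If $t=1$ and $X$ is a copy of $X_n$, then
\[
1-(1-\Delta^U_a/2)^{2K}\le C_0\,\Delta^U_b .
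\]
\end{proposition}
\begin{proof}
We write $\lesssim$ for inequalities whose constants depend only on $\kappa$. Let $\xi\in\ell^2(U)$, and put $\mathcal E=\langle\Delta_b^U\xi,\xi\rangle$ and $\xi_0=\xi|_X$. For $x\in X$, let $j_x$ be the number of $b$-edges of $X$ at $x$ which are active. Apply \eqref{young} to the active $b$-edges in the attached trees. This gives
\[
8\mathcal E\ge\sum_{\substack{xy\text{ active}\\ b\text{-edge of }X}}|\xi(x)-\xi(y)|^2+\frac12\sum_{x\in X}(8-j_x)|\xi(x)|^2+2\|\xi-\xi_0\|^2 .
\]
Let $J\subset X$ be the set where $\omega$ has $\delta_b$-coordinate $1$; there $j_x=0$. The middle sum controls both the values on $J$ and the inactive edges of $X$. Therefore
\begin{equation}\label{hardy}
\|\xi-\xi_0\|^2+\|1_J\xi_0\|^2+\sum_{i=1}^4\|\xi_0-\pi(b_i)\xi_0\|^2\lesssim\mathcal E .
\end{equation}
Let $\xi_1$ be the projection of $\xi_0$ to $\mathcal S$. Since $b_1=c_1$ and $b_2=c_2$, we have $\|\xi_0-\xi_1\|^2\lesssim\mathcal E$. So \eqref{hardy} also holds with $\xi_1$ in place of $\xi_0$.

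Let $M$ be the average of $\pi$ over our list of sixteen elements. Then the mean of $\pi(w_d)$ over $d\in D$ is $M^K$. The operators $\pi(c_4w_d)$ commute with $Q$ and with all functions of $d(\cdot)$. Lemma~\ref{indep} therefore gives
\begin{equation}\label{hop}
\|\xi_1-\pi(b_4)\xi_1\|^2=\frac1{|D|}\sum_d\|\pi(c_4)^*\xi_1-\pi(w_d)\xi_1\|^2\ge\|\xi_1\|^2-\|M^K\xi_1\|^2 .
\end{equation}
The last step bounds a mean square distance from below by the variance.

Write $\omega|_X=\vartheta_X+\mathcal L\psi$. Let $N$ be the set of $x\in X$ such that $\psi(\bar xw)\notin\FF\delta_b$ for some $w\in B$. The $\delta_b$-coordinate of $\omega(x)$ is a function of $\bar x$ and $d(x)$. For $x\in N$, with $\bar x$ fixed, it is a nonconstant affine function of the variable $d\in D$. So it equals $1$ for half of all $d$. Functions of $\bar x$ commute with $Q_2$, and Lemma~\ref{indep} gives
\begin{equation}\label{flag}
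\|1_N\xi_1\|^2\le2\|1_J\xi_1\|^2 .
\end{equation}

Put $\xi'=1_{X\setminus N}\xi_1$. By \eqref{hardy}, \eqref{hop} and \eqref{flag},
\[
\|\xi-\xi'\|^2\lesssim\mathcal E\quad\text{and}\quad\langle(1-M^{2K})\xi',\xi'\rangle\lesssim\mathcal E .
\]
For $x\in X\setminus N$, the configuration agrees with $\vartheta_X$ on $xB$, except possibly in the $\delta_b$-coordinate. So the active $a$-paths of length at most $K$ from $x$ are exactly those of $X$. Hence $(1-\Delta^U_a/2)^K\xi'=M^K\xi'$. The operator $1-(1-\Delta^U_a/2)^{2K}$ is a positive contraction, so the claim follows from the triangle inequality for its quadratic form.
\end{proof}

\begin{theorem}\label{gap}
The element $H$ of \eqref{H} is invertible in $C_r^*(\Gamma)$.
\end{theorem}
\begin{proof}
Put $h=A'-A$ and $T=(A+A'-1)+ih$. Embed $C_r^*(\Gamma)$ into $M_2(C(\CC)\rtimes_rG)$ by $x\mapsto\operatorname{diag}(x,sxs)$ and $s\mapsto\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. After conjugation by a scalar unitary, $H$ is off-diagonal with entries $T$ and $T^*=sTs$. So it suffices to show that $T$ is bounded below, uniformly over all configurations. If $t=0$, then $\Delta_a=\Delta_b=1$ and this is clear. Let $t=1$.

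\emph{Step 1: one leaf.} Let $U$ be as above. In this step $A,A',h,T$ are formed from $\Delta_a^U$ and $\Delta_b^U$. We claim that $\|T\xi\|\ge\|\xi\|/100$. Exchanging $a$ and $b$ replaces $T$ by $T^*$, and the argument below uses only $|\operatorname{Im}\langle T\xi,\xi\rangle|$ and $\|h\xi\|$. So we may assume that $X$ is a copy of $X_n$.

For $0\le x\le2$ we have $1-(1-x/2)^{2K}\ge\frac12\min(Kx,1)$. Since $K=4C_0$, Proposition~\ref{dom} gives $\Delta^U_b\ge\min(2\Delta^U_a,1/(2C_0))$. The function $x\mapsto x/(x+\varepsilon)$ is operator monotone. Hence $A'\ge2A(1+A)^{-1}-2C_0\varepsilon$, and so
\[
h+\tfrac1{100}\ge\tfrac12A(1-A)\ge0 .
\]
Suppose $\|\xi\|=1$ and $\|T\xi\|<1/100$. Taking imaginary parts gives $\langle(h+\frac1{100})\xi,\xi\rangle\le\frac2{100}$. Since $\|h+\frac1{100}\|\le2$, it follows that $\|h\xi\|\le0.21$. Now $T=(2A-1)+(1+i)h$, so $\|(2A-1)\xi\|\le0.31$. On the other hand,
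\[
\|(2A-1)\xi\|^2=1-4\langle A(1-A)\xi,\xi\rangle\ge0.84 .
\]
This contradiction proves the claim. It also holds if $U$ spans a forest, since then $\|T-1\|\le12\varepsilon$.

\emph{Step 2: patching.} Take $\{1\}$ as the root. Let $\theta\colon G\to[0,\pi/2]$ be $\pi/(2R)$-Lipschitz, equal to $0$ within distance $1$ of the cores, and equal to $\pi/2$ at distance $R+1$ or more from them. Put $\phi_0=\sin\theta$. Let $\phi_X$ be the restriction of $\cos\theta$ to the $(R+1)$-neighbourhood of $X^\circ$. These neighbourhoods are disjoint and not adjacent, by Lemma~\ref{cores}.

Let $U_0$ be the complement of the cores, and let $U_X$ be the $(R+2)$-neighbourhood of $X$. Each $U_j$ contains the support of $\phi_j$ and its neighbours. By the Schur test, the isometry $v\xi=(\phi_j\xi)_j\in\bigoplus\ell^2(U_j)$ intertwines $\Delta_a$ with $\bigoplus\Delta_a^{U_j}$ up to $\pi/(2R)$. The same holds for $\Delta_b$. By the resolvent identity, $v$ intertwines $T$ with the sum of the operators from Step~1 up to $\sqrt2\pi/(R\varepsilon)<1/200$. The set $U_0$ spans a forest, so Step~1 applies to every summand. Thus $\|T\xi\|\ge\|\xi\|/200$.
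\end{proof}

We define $p=1_{(0,\infty)}(H)\in C_r^*(\Gamma)$.

\section{Exotic crossed products and the index}

Fix $m$. Let $\Omega_m$ be the compact space of labellings of the Cayley tree of $F$ which share no reduced path of length $r_j$ with $Y_j\sqcup sY_j$, for any $j\le m$. By \eqref{avoid} it contains $\ell_k(\Theta)$ for $m\le k\le\infty$. It also contains the universal covers of $X_n$ and $sX_n$ for $n>m$.

Adding such a tree to the relators of $G_m$ preserves both the group and the small cancellation condition. By (S1), the tree therefore embeds as a root in the Cayley graph of $G_m$. Let $\Y_m$ be the locally compact space of all these roots and their translates. The roots which contain $1$ form a copy of $\Omega_m$. It is compact and open, and it meets every orbit. The reduction of the groupoid $\Y_m\rtimes G_m^+$ to it is $\Omega_m\rtimes F^+$. Hence $\nu$ extends to an invariant measure on $\Y_m$.

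Let $\mathcal F_m\subset\CC_m$ be the closed invariant set of configurations whose active graph is a forest, and put
\[
B_m=C(\mathcal F_m)\rtimes_rG_m^+ .
\]
By Lemmas~\ref{extend} and~\ref{active}, $W\mapsto\omega_W$ is a continuous equivariant map $\Y_m\to\mathcal F_m$. It gives a covariant representation $\Sigma_m$ of $(C(\mathcal F_m),G_m^+)$ on $L^2(\Y_m,\nu)$. We first show that $\Sigma_m$ factors through $B_m$ modulo compact operators. Step~1 of the following proof is an argument of Ozawa \cite{Oz}.

\begin{lemma}\label{koopman}
The representation $\Sigma$ of the algebraic crossed product of $C(\Omega_m)$ by $F^+$ on $L^2(\Omega_m,\nu)$ satisfies $\|\Sigma(x)\|_\ess\le\|x\|_r$.
\end{lemma}
\begin{proof}
We may work in the larger space $L^2(\Theta)$, and we may assume that the coefficients of $x$ are locally constant.

\emph{Step 1.} We first prove the same statement for $C(\Theta)$. Decompose $L^2(\Theta)=\bigoplus\mathcal H_J$ over the finite sets $J$ of edges of the tree. Here $\mathcal H_J$ consists of the functions of the coordinates in $J$ which have mean zero in each of them; it has finite dimension. For $J\ne\emptyset$, let $\zeta_J$ be the probability measure on $J$ proportional to $1+d(1,e)$.

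The average of $d(1,e)$ over $J$ tends to infinity as $J$ leaves every finite family of sets. So $\|g\zeta_J-\zeta_{gJ}\|_1\to0$ for fixed $g$. Likewise $\|\zeta_J-\zeta_{J'}\|_1\to0$ if $J$ and $J'$ differ within a fixed finite set. A locally constant function maps $\mathcal H_J$ into a sum of such spaces $\mathcal H_{J'}$. Hence the isometry $\mathcal H_J\ni\xi\mapsto\xi\otimes\sqrt{\zeta_J}$ is an intertwiner modulo compact operators. Its target is a regular representation, because $F^+$ acts freely on the edges.

\emph{Step 2.} Let $U_k$ be the union of the $j$-bad paths with $j>k$. We claim that for every $R$, and all large $k$, the $R$-neighbourhood of $U_k$ almost surely has finite components.

Call two of these bad paths adjacent if their distance is at most $2R+1$. By \eqref{lambda} the resulting graph is almost surely locally finite. So an infinite component gives a ray $\tau_1,\tau_2,\dots$ in which non-consecutive paths are disjoint. Separate the even and odd indices and use the Cauchy--Schwarz inequality. This shows that $N$ given paths of this kind are all bad with probability at most $\prod\lambda^{|\tau_i|/2}$. The expected number of such chains with a given first path is therefore at most a constant times
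\[
\Bigl(C_R\sum_{j>k}(r_j+1)(32\sqrt\lambda)^{r_j}\Bigr)^{N-1},
\]
where $C_R$ depends only on $R$. For large $k$ this tends to zero with $1/N$, which proves the claim.

\emph{Step 3.} Apply \S\ref{loc}(a) with two slowly varying functions of $d(1,U_k)$. The first is supported where this distance is at most some $R$. The second is supported where it is large compared with the range of $x$. The error can be made as small as we like, independently of $k$.

On the first part, use \S\ref{loc}(b) with $\eta=0$. For $\zeta$ take the uniform measure on the component of $1$ in a sufficiently large neighbourhood of $U_k$; this component is finite for large $k$. We obtain the bound $\|x\|_r$. On the second part, $x$ acts as if $\ell_\infty$ were replaced by the continuous equivariant map $\ell_k\colon\Theta\to\Omega_m$. So Step~1 applies.
\end{proof}

We say that $x=\sum f_gu_g$ has \emph{range} at most $\rho$ if $d(1,g\cdot1)\le\rho$ for all $g$ occurring, and each $f_g$ depends only on $t$ and the values on $B(1,\rho)$.

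\begin{lemma}\label{outer}
For $\rho,\eta>0$ there is $R$, depending only on $\rho,\eta$ and $G_m$, with the following property. If $x$ has range at most $\rho$ and $\xi$ is supported in $\{W:d(1,W)\ge R\}$, then
\[
\|\Sigma_m(x)\xi\|\le(\|x\|_{B_m}+\eta\|x\|_1)\|\xi\| .
\]
Moreover, $\|\Sigma_m(x)\|_\ess\le\|x\|_{B_m}$.
\end{lemma}
\begin{proof}
Let $y(W)$ be the first point of $W$ nearest to $1$, in a fixed ordering of $G_m$. Nearest point projections to convex sets in a hyperbolic graph are coarsely Lipschitz. So $d(gy(g^{-1}W),y(W))$ is bounded in terms of $\rho$ and $G_m$. The first claim follows from \S\ref{loc}(b), applied to $W\mapsto\zeta(y(W))$ with $\zeta$ from Lemma~\ref{hyp}.

For any $R'$, the set $\{d(1,W)\le R'\}$ is a finite disjoint union of translates of clopen subsets of $\Omega_m$. The crossed product over this set is therefore a corner of a matrix algebra over the crossed product of $C(\Omega_m)$ by $F^+$. So Lemma~\ref{koopman} bounds the essential norm of $\Sigma_m(x)$ there. Combine the two estimates by \S\ref{loc}(a), using slowly varying functions of $d(1,W)$.
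\end{proof}

Let $E_m$ be the algebra of pairs $(T,b)\in\mathcal L(L^2(\Y_m))\oplus B_m$ such that $T$ represents the image of $b$ in the Calkin algebra. It is an extension
\[
0\to\mathcal K\to E_m\to B_m\to0,
\]
and the quotient map from the universal crossed product to $B_m$ factors through it. By (A1), the composition
\[
\ktop_*(G_m^+;C(\mathcal F_m))\to K_*(E_m)\to K_*(B_m)
\]
is an isomorphism. Hence $K_0(E_m)$ is the direct sum of $K_0(\mathcal K)=\Z$ and the range of the assembly map. Let
\[
\ind_m\colon K_0(E_m)\to\Z
\]
be the projection onto the first summand.

\begin{proposition}\label{transfer}
For every $j$ and every $x\in\C[\Gamma_j]$ we have
$\limsup_m\|x\|_{E_m}\le\|x\|_{C_r^*(\Gamma)}$.
\end{proposition}
\begin{proof}
Let $m$ exceed the range of $x$, and write $\|x\|$ for the norm in $C_r^*(\Gamma)$.

The hyperbolic group $G_m$ has property~A. So by \S\ref{loc}(a) the norm $\|x\|_{B_m}$ is attained, up to $\|x\|_1/m$, on vectors supported in balls whose radius depends only on $G_m$ and $m$. By sparseness and Lemma~\ref{extend} with root $\{1\}$, every configuration in $\CC_m$ agrees on a slightly larger ball with a configuration in $\CC$. Hence
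\[
\|x\|_{B_m}\le\|x\|+\|x\|_1/m .
\]

Let $R$ be given by Lemma~\ref{outer} for $\rho=m$ and $\eta=1/m$. By that lemma and \S\ref{loc}(a), it remains to show that $\|\Sigma_m(x)\xi\|\le\|x\|\|\xi\|$ for every locally constant $\xi$ supported in $\{d(1,W)\le R+m\}$.

For $n>m$ fix a leaf $X_n\subset G$. Let $g\in G^+$ satisfy $d(1,g^{-1}X_n)\le R+2m$. Lift a shortest path from $1$ to $g^{-1}X_n$ to $G_m$, and develop the universal cover of this leaf from the end point. This gives a root $W_n(g)\in\Y_m$. By convexity and sparseness, it does not depend on the path, and it agrees with $g^{-1}X_n$ on a large ball around $1$. By Lemma~\ref{extend}, $\omega_{W_n(g)}$ and $g^{-1}\omega_{X_n}$ then agree on $B(1,m)$.

Put $\xi_n(g)=\xi(W_n(g))$ for these $g$, and $\xi_n(g)=0$ otherwise. In the regular representation on $\ell^2(G^+)$ given by $\omega_{X_n}\in\CC$, we obtain
\[
x\xi_n=(\Sigma_m(x)\xi)_n .
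\]
Finally, $\|\xi_n\|^2/(2|X_n|)\to\|\xi\|^2$, and the same holds for $\Sigma_m(x)\xi$. To see this, cut the support according to the value of $y(W)$. This reduces the claim to functions on $\Omega_m$, where it is the convergence of the statistics of $X_n$ and $sX_n$ to $\nu$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(2)]
Proposition~\ref{transfer} gives a $*$-homomorphism
\[
C_r^*(\Gamma)\to\prod E_m\Big/\bigoplus E_m .
\]
Composing with the maps $\ind_m$, we obtain
\[
\ind\colon K_0(C_r^*(\Gamma))\to\prod\Z\Big/\bigoplus\Z .
\]
By (A2) and (A3), every class in the range of $\mu$ comes from $\ktop_0(G_j^+;C(\CC_j))$ for some $j$. For $m\ge j$, its image in $K_0(E_m)$ lies in the range of the assembly map of $G_m^+$. So $\ind$ vanishes on the range of $\mu$.

We now compute $\ind[p]$. In $B_m$ we have $\Delta_a\ge1/4$, since the active graphs are forests. By Lemma~\ref{active}, the subspace $L^2(\Omega_m,\nu)$ reduces $\Sigma_m(\Delta_a)$.

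On its complement the active component of $1$ is finite. Apply \S\ref{loc}(b) to $1-\Delta_a$, with the uniform measure on this component. This gives $\Sigma_m(\Delta_a)\ge1/4$ there.

On $L^2(\Omega_m,\nu)\subset L^2(\Theta)$, the operator $\Sigma_m(\Delta_a)$ is the usual Laplacian of $F_a$. It vanishes on the constants. It is at least $1/4$ on their complement, which is contained in a multiple of the regular representation of $F_a$.

Let $e\in\mathcal K\subset E_m$ be the projection onto $\C1_{\Omega_m}$. Then $se=es=e$, and we have shown that $A$ and $A'$ are within $4\varepsilon$ of $1-e$ in $E_m$. So the element $H_m\in E_m$ defined by \eqref{H} is within $16\varepsilon<1$ of the symmetry $(1-2e)s$. Its positive spectral projection therefore has the class
\[
\bigl[\tfrac12(1+s)\bigr]-[e]\in K_0(E_m).
\]
The first term comes from a finite subgroup, so it lies in the range of the assembly map. Hence $\ind[p]=(-1,-1,\dots)$, which has infinite order.
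\end{proof}

\section{The coarse embedding}

It suffices to embed the subgroup $V\rtimes G$ of index two. We identify its Cayley graph with $V\times G$. An edge either moves $g$ along an edge of $G$, or adds to $v$ the functional $t$ or a coordinate functional at $g$.

By \cite{DG}, it is enough to find, for each $\eta>0$, unit vectors $\xi_x$ in a Hilbert space with two properties:
\begin{equation}\label{crit}
\|\xi_x-\xi_y\|\le\eta\ \text{ for neighbours},\qquad
\langle\xi_x,\xi_y\rangle\to0\ \text{ uniformly as }d(x,y)\to\infty .
\end{equation}
We construct them by gluing along a partition of unity on $G$. Call a leaf \emph{large} if its index exceeds $m$.

\begin{lemma}\label{partition}
For each $m$ there are $R$, with $R+100r_m<r_{m+1}$, and functions $\phi_j$ on $G$ with the following properties. We have $\sum\phi_j^2=1$, and $\|\phi(g)-\phi(g')\|_2\le3/\sqrt m$ for neighbours $g,g'$. The support of each $\phi_j$, together with its neighbours, lies in the $R$-neighbourhood of a vertex or of a large leaf.
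\end{lemma}
\begin{proof}
Put $\rho=3+2\max_{j\le m}\diam X_j$. Take $n\ge m+2$ and $\zeta$ from Lemma~\ref{hyp} for $G_m$, $\rho$ and $\eta=1/m$. Take $\{1\}$ as the root, and let $O$ be the union of $\{1\}$ and the cores of the large leaves. By sparseness and Lemma~\ref{cores}, these sets have mutual distance more than $6n+2$.

If $d(g,O)>n+1$, choose a geodesic from $g$ to $1$, and let $y(g)$ be its point at distance $n$ from $g$. We claim that $d(y(g),y(g'))\le\rho$ for neighbours $g,g'$ of this kind.

This is clear if $y(g)$ lies on both geodesics. Otherwise it lies on a simple bigon formed by parts of the two geodesics and possibly the edge $gg'$. By (S4) it lies on a face which meets both sides. If the leaf $X$ of this face is not large, the claim follows.

Suppose $X$ is large. Each side contains at most half of the face, up to one edge. So the geodesic from $g$ runs through $X$ for at least $490r_X$ steps, on a segment which contains $y(g)$. The first point $x$ of this segment satisfies $d(g,x)\le n$ and $|x|\ge d(1,X)+490r_X$. Then $x\in X^\circ$, which contradicts $d(g,O)>n+1$. This proves the claim.

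By sparseness we may regard $g^{-1}y(g)$ as an element of $G_m$. Put $\zeta_g=g\,\zeta(g^{-1}y(g))\in\Prob(B(g,n))$. Then $\|\zeta_g-\zeta_{g'}\|_1\le1/m$.

Let $\theta\colon G\to[0,\pi/2]$ be $\pi/(2n)$-Lipschitz, equal to $0$ within distance $2n$ of $O$, and equal to $\pi/2$ at distance $3n$ or more. Take the functions $g\mapsto\sin\theta(g)\,\zeta_g(h)^{1/2}$ for $h\in G$. Add the restrictions of $\cos\theta$ to the $3n$-neighbourhoods of $\{1\}$ and of the large cores. These functions have the required properties with $R=3n+1$.
\end{proof}

\begin{lemma}\label{leafembed}
Fix $m$ and $R$ as above. Let $X$ run through the large leaves, and let $U$ be the $R$-neighbourhood of $X$. Then the components of $V\times U$ have maps to Hilbert space which are uniformly Lipschitz along edges and uniformly proper for the word metric of $V\rtimes G$.
\end{lemma}
\begin{proof}
Take $X$ as the root. For every other leaf $X'$, choose a lift $h\in X'$ of each point of $\bar X'\setminus\bar P_{X'}$. Lemma~\ref{extend} gives a continuous linear map
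\[
\Phi\colon\FF\times\Lambda^{\bar X}\times\Lambda^{G\setminus X}\to\CC .
\]
It sends $(t,\psi,\eta)$ to the configuration which equals $t\vartheta_X+\mathcal L\psi$ on $X$, equals $\eta$ at the other vertices outside the cores, and has $\psi_{X'}(\bar h)=\eta(h)$ for the chosen lifts $h$.

The map $\Phi$ has a linear right inverse $\Psi$, obtained by reading off these data. The coordinate of $\Psi(t,\omega)$ at $h$ depends only on $t$ and the values of $\omega$ on $B(h,K)$. The same holds for its coordinate at $\bar x$, with any lift $x$ in place of $h$. Moreover, by Lemma~\ref{extend} there is $R'$, independent of $X$, such that the value of $\Phi$ at $g\in U$ depends only on $t$ and the data on $B(g,R')$.

After a translation, a component of $V\times U$ is $V_U\times U$, where $V_U$ is spanned by $t$ and the coordinate functionals on $U$. For $v\in V_U$ write $\Phi^*v=(v_0,v_1,v_2)$. Here $v_1$ is a $\Lambda^*$-valued function on $\bar X$, and $v_2$ is one on the $(R+R')$-neighbourhood of $X$. Let $\pr$ be a nearest point map from this neighbourhood to $X$. Its fibres have bounded size, so $v_2$ is a lamp configuration over $X$ with values in a fixed finite group. Consider the map
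\[
(v,g)\mapsto\bigl((v_1,\overline{\pr g}),\,(v_2,\pr g)\bigr)
\]
into the product of the lamplighter graphs over $\bar X$ and $X$, with their $F'$-metrics. It is uniformly Lipschitz, because $\Phi$ is local and $X$ is isometrically embedded.

Suppose the images of $(v,g)$ and $(v',g')$ are at bounded distance. Then $g'$ is close to $g$. Also $\Phi^*(v-v')$ is supported close to $g$, and close to $\overline{\pr g}$. Since $v-v'=\Psi^*\Phi^*(v-v')$, it is a combination of $t$ and coordinate functionals close to $g$. So the map is uniformly proper. Now apply Lemma~\ref{lamp}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(1)]
Let $U_j$ be the neighbourhood belonging to $\phi_j$ in Lemma~\ref{partition}. We choose unit vectors $\xi^j_x$ for $x\in V\times U_j$, using orthogonal Hilbert spaces for different components.

If $U_j$ is a ball, the components are uniformly bounded, and we take $\xi^j$ constant on each of them. If $U_j$ is the neighbourhood of a leaf, let $f$ be the map from Lemma~\ref{leafembed}. On each component we take vectors with inner products $\exp(-c\|f(x)-f(y)\|^2)$. Here $c>0$ is independent of $j$, and so small that $\|\xi_x^j-\xi_y^j\|\le1/m$ along edges.

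Put $\xi_{(v,g)}=\bigoplus_j\phi_j(g)\,\xi^j_{(v,g)}$. These vectors satisfy \eqref{crit} with $\eta=4/\sqrt m$. Since $m$ is arbitrary, $\Gamma$ embeds coarsely.

The last statement of the theorem follows from \cite{Tu}, because the range of $\mu$ is the range of $\gamma$.
\end{proof}

\begin{remark}
(a) The projection $p$ has canonical trace $1/2$, since $H$ is off-diagonal in the matrix picture used for Theorem~\ref{gap}. So the trace obstruction of \cite{OA1} does not detect it.

(b) The group $\Gamma$ is not exact, because it contains regular graphs of large girth isometrically \cite{Wi}. It also has torsion, and we have not tried to make it finitely presented.
\end{remark}

Our method leaves two problems open.

\begin{question}
(1) Is there a torsion-free, finitely presented group with the properties in Theorem~\ref{main}?

(2) Does every exact group satisfy the Baum--Connes conjecture? Our index comes from representations which are limits of regular ones without being regular. An exact counterexample would need a different source.
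\end{question}

\end{document}
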